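\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\zero{{\mathbf 0}}
\newcommand\eps{\varepsilon}
\newcommand\aut{\operatorname{Aut}}
\newcommand\Fol{\text{\normalfont F\o l}}
\newcommand\own{{\mathrm{in}}}
\newcommand\oth{{\mathrm{out}}}
\def\pair|#1|{{\ll}#1{\gg}}

\begin{document}
\title{On the isoperimetry of the group associated to $z^2-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We show that the Basilica group, the iterated monodromy group of
  $z^2-1$, has F\o lner function $\exp(r^4)$ and return probability
  $\exp(-n^{2/3})$, up to constant factors in the exponents.

  We also find all its $\ell^p$-isoperimetric profiles and the entropy
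  of its simple random walk. For the analogous group on $s$ generators
  the two exponents are $2s$ and $s/(s+1)$.

  The main point is that, in every isometric action on $L^1$, suitable
  elements supported deep in the tree move a vector far less than their
  word length would allow.
\end{abstract}
\maketitle

\section{Introduction}
This paper measures how amenable the iterated monodromy group of
$z^2-1$ is. That group, now called the Basilica group, has exponential
growth and no non-abelian free subgroup~\cite{BG,GZ}, and it is
amenable~\cite{BV}. We compute its F\o lner function, and with it the
decay of its heat kernel. The argument applies to a family of groups
$G_s$, considered in~\cite{BV,PR}, of which the Basilica group is $G_2$.

For a group $G=\langle a_0,\dots,a_{s-1}\rangle$, let $\Fol(r)$ be the
least size of a non-empty finite set $A\subset G$ with
$|Aa_i\triangle A|\le|A|/r$ for all $i$. Let $\Lambda_p(v)$ be the
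infimum of $\max_i\|f(\cdot\,a_i)-f\|_p/\|f\|_p$ over the functions
$f\ne0$ on $G$ supported on at most $v$ points. The sign $\asymp$ means
that the ratio of the two sides lies between two positive constants.

Our result is the following.
\begin{thm}\label{thm:main}
  Let $s\ge2$, and let $G=G_s$ be the group of automorphisms of the
  binary rooted tree generated by
  \[a_0=\pair|a_{s-1},1|\pi,\qquad a_i=\pair|a_{i-1},1|\quad(0<i<s),\]
  where $\pi$ exchanges the two top branches. Write $v*g$ for the
  automorphism acting as $g$ below the vertex $v$ and trivially
  elsewhere. Let $\mu$ be a symmetric probability measure on $G$ with
  finite generating support.
  \begin{enumerate}
  \item For every $g\in\gamma_3(G)$ there is a constant $C_g$ such
    that, for every linear isometric action of $G$ on an $L^1$ space,
    every vector $f$ and every vertex $v$ of level $n$,
    \[\|(v*g)f-f\|\le C_g\,2^{n/2s}\max_i\|a_if-f\|\]
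    (Proposition~\ref{prop:disp});
  \item $\log\Fol(r)\asymp r^{2s}$ for $r\ge1$
    (Propositions~\ref{prop:lower} and~\ref{prop:upper});
  \item for every $p\in[1,\infty)$, we have
    $\Lambda_p(v)\asymp(\log v)^{-1/2s}$ for $v\ge2$
    (Propositions~\ref{prop:lower} and~\ref{prop:upper});
  \item $-\log\mu^{2n}(1)\asymp n^{s/(s+1)}$ for $n\ge1$
    (Proposition~\ref{prop:return});
  \item the mass $N(\lambda)$ of $[1-\lambda,1]$ for the spectral
    measure of $\mu$ in the regular representation satisfies
    $-\log N(\lambda)\asymp\lambda^{-s}$ as $\lambda\to0$
    (Proposition~\ref{prop:spectrum});
  \item for $s=2$, the entropy of the simple random walk at time $n$ is
    $\asymp n^{2/3}$ (Proposition~\ref{prop:entropy}).
  \end{enumerate}
\end{thm}

Bartholdi and Vir\'ag~\cite{BV} proved that the return probability of
the Basilica group is at least $\exp(-Cn^{2/3})$, and indicated the
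corresponding bound for $G_s$. By standard arguments this gives
$\Fol(r)\le\exp(Cr^4)$ for $s=2$. Matte Bon, Nekrashevych and
Zheng~\cite[\S1]{MNZ} ask for methods giving sharper lower bounds on
return probabilities than those derived from entropy, and name the
Basilica group as an example. Theorem~\ref{thm:main} shows that for
this group the entropy bound already has the right order.

In the other direction, the closest result we know is the inequality of
Erschler and Zheng~\cite[Corollary~1.2]{EZ} for groups containing
direct sums. The elements $v*g$ of level $n$ have word length
$O(2^{n/s})$, so for the Basilica group that inequality gives
$\Fol(r)\ge\exp(cr^2)$, and a return probability at most
$\exp(-cn^{1/2})$. We close the gap by replacing word length with its
square root; this is statement~(1).

That statement resembles the moving particle lemma of Chen~\cite{Chen},
in which a resistance replaces a distance. Its proof is related to the
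metric cotype inequalities of Mendel and Naor~\cite{MN}, and borrows the
idea of smoothing before linearizing from their work and
from~\cite{GMN}. Sharp metric cotype for $L^1$ is the subject
of~\cite{CWX}; we do not use it, because we iterate and cannot afford
to lose a constant factor at each step. We do not determine the rate of
escape on the Basilica group: it is at least of order $n^{2/3}$
by~(6), and at most of order $n^{5/6}$ by~\cite{BV}.

\section{Groups and Actions on $L^1$}
This section fixes notation and proves two general lemmas. The letters
$C,c$ denote positive constants, which may change from line to line.
Until the end of Section~\ref{sec:disp} they depend only on $s$ and on
their subscripts, and never on the action or on the vector $f$.

\subsection{Recursion}
Automorphisms act on the right on $T=\{0,1\}^*$, and we write
$g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. The \emph{section} $h|_v$ is
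defined by $(vw)^h=v^hw^{h|_v}$, so that
\begin{equation}\label{eq:conj}
  (v*g)^h=v^h*g^{h|_v}.
\end{equation}
Put $a=a_0$ and $K=\gamma_3(G)=[G',G]$. We have $a_i=0^i*a$ and
\begin{equation}\label{eq:square}
  a^2=\pair|a_{s-1},a_{s-1}|=(0^s*a)(10^{s-1}*a),\qquad
  (0*g)^{a^{-1}}=1*g.
\end{equation}

Let $\sigma$ be the substitution $a_i\mapsto a_{i+1}$ for $i<s-1$, and
$a_{s-1}\mapsto a^2$. For a word $w$, the word $\sigma(w)$ represents
$\pair|w,a_{s-1}^m|$, where $m$ is the exponent sum of $a_{s-1}$ in
$w$. Therefore $\sigma^j(w)$ fixes $0^j$ with section $w$, and it equals
$0^j*w$ if all exponent sums of $w$ vanish. In particular
$0^j*G'\le G'$ and $0^j*K\le K$. Since $\sigma^s(a_i)=a_i^2$, we have
for $p=2^\nu$:
\begin{equation}\label{eq:powers}
  a_i^p\text{ fixes }0^{s\nu}\text{ with section }a_i,\qquad
  [a_i^p,a_j^p]=0^{s\nu}*[a_i,a_j].
\end{equation}

\subsection{Displacement}
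Fix a left action of $G$ by linear isometries on a real space
$L^1(\Omega)$, and a vector $f$. Put
\[\delta(g)=\|gf-f\|,\qquad\eps=\max_i\delta(a_i),\qquad
  \rho_j=2^{j/2s}.\]
The function $\delta$ is symmetric and subadditive. Probability
measures on $G$ act on $L^1(\Omega)$ as contractions.

For $\theta\in G$ and $t>0$ put
$S_\theta^t=\exp(t(\theta+\theta^{-1}-2))$. This is the average
$\E\,\theta^N$, where $N$ is the difference of two independent Poisson
variables of mean $t$; note that $\E|N|\le\sqrt{2t}$.

\begin{lem}\label{lem:smooth}
  Let $\theta_1,\dots,\theta_n\in G$ commute, let
  $S=\prod_iS_{\theta_i}^t$, and let $F\in L^1(\Omega)$. Then
  \begin{enumerate}
  \item $\|SF-F\|\le\sum_i\E\|\theta_i^NF-F\|
    \le\sqrt{2t}\sum_i\|\theta_iF-F\|$;
  \item the operator $(\theta_1\cdots\theta_n-1)S$ has norm at most
    $2\sqrt{n/t}$;
  \item $\|(\theta_1\cdots\theta_n-1)SF-\sum_i(\theta_i-1)SF\|
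    \le n^2t^{-1/2}\max_i\|\theta_iF-F\|$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The first claim is the triangle inequality. For the second we may
  assume $n\le t$. The Poisson law shifted by $1$ has density
  $k\mapsto k/t$ with respect to the unshifted one, and this density
  has second moment $1+1/t$. By the Cauchy--Schwarz inequality, the
  product of $n$ Poisson laws is within $\ell^1$-distance
  $((1+1/t)^n-1)^{1/2}\le\sqrt{2n/t}$ of its shift by $(1,\dots,1)$.
  Further convolution does not increase that distance.

  For the third claim, use the identity
  \[\theta_1\cdots\theta_n-1-\sum_i(\theta_i-1)
    =\sum_{i<j}\theta_1\cdots\theta_{i-1}(\theta_i-1)(\theta_j-1),\]
  and apply the second claim to each $(\theta_j-1)S_{\theta_j}^t$.
\end{proof}

\subsection{Thinning}
The next lemma is the only place in the proof of
Theorem~\ref{thm:main}(1) where the geometry of $L^1$ is used. It is
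important that its first inequality loses no constant.

\begin{lem}\label{lem:thin}
  Let $W,I$ be finite sets, and let $x$ and $x_{w,\eta}$, for $w\in W$
  and $\eta\in I$, be elements of $L^1(\Omega)$. Assume that
  $\|x+\sum_wx_{w,\eta_w}\|\le Y$ for all $(\eta_w)\in I^W$.
  \begin{enumerate}
  \item Let $q\ge1$ be an integer. Let $\eta_w,\eta'_w$ be uniform in a
    non-empty subset of $I$, and let $b_w\in\{0,1\}$ have mean
    $1/(2q^2)$, all these variables being independent. Then
    \[\E\Big\|\sum_wb_w(x_{w,\eta_w}-x_{w,\eta'_w})\Big\|\le Y/q.\]
  \item For all $\eta,\eta'\in I$ we have
    $\sum_w\|x_{w,\eta}-x_{w,\eta'}\|\le4\sqrt{|W|}\,Y$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Evaluate all functions at a point of $\Omega$. We get real random
  variables $\xi_w=x_{w,\eta_w}$ and $\xi'_w=x_{w,\eta'_w}$. Put
  $\psi_w(t)=|\E e^{it\xi_w}|^2=\E\cos t(\xi_w-\xi'_w)$. Since
  $1-\cos qu\le q^2(1-\cos u)$, we have
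  \[|\E e^{it\xi_w}|\le1-\frac{1-\psi_w(t)}2
    \le1-\frac{1-\psi_w(qt)}{2q^2}=\E e^{itqb_w(\xi_w-\xi'_w)}.\]
  Multiply over $w$, and use the formula
  $\E|Z|=\frac2\pi\int_0^\infty(1-\operatorname{Re}\E e^{itZ})t^{-2}dt$.
  This gives $q\,\E|\sum b_w(\xi_w-\xi'_w)|\le\E|x+\sum\xi_w|$, and the
  first claim follows by integration over $\Omega$.

  For every choice of signs, $\sum\pm(x_{w,\eta}-x_{w,\eta'})$ is a
  difference of two sums as in the hypothesis, so has norm at most
  $2Y$. For real numbers $u_w$ and uniform random signs, Khintchine's
  inequality gives
  $\E|\sum\pm u_w|\ge(\frac13\sum u_w^2)^{1/2}\ge\sum|u_w|/\sqrt{3|W|}$.
  Integration gives the second claim.
\end{proof}

\section{Algebraic Properties}
We now produce many commuting conjugates of the powers of $a$, and show
how $K$ is recovered from them.

Let $V=\{x0^{s-1}x'0^{s-1}:x,x'\in\{0,1\}\}$, a set of four vertices of
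level $2s$. By~\eqref{eq:square}, $a^4=\prod_{v\in V}v*a$. The element
$\omega=\pair|a,a^{-1}|=a_1(a_1^{-1})^{a^{-1}}$ belongs to $G'$. Define
two elements of $K$ by
\[\varphi=[0^s*\omega,a^{-1}]=(0^s*\omega^{-1})(10^{s-1}*\omega),
  \qquad\tau=(a^4)^\varphi a^{-4}.\]
The element $\varphi$ changes the $(s+2)$nd letter of each $v\in V$,
and that letter is $0$. Hence $V^\varphi\cap V=\emptyset$. It follows
that $(a^4)^\varphi$ commutes with $a^4$, and that $\tau^{-1}$ fixes
$0^{2s}$ with section $a$.

Let $X=V\times\{0,1\}$. For $(v,e)\in X$ put
$(v,e)*g=(v*g)^{\varphi^e}$, and extend this notation to words in the
alphabet $\{0,1\}\cup X$ by $(ww')*g=w*(w'*g)$.

\begin{defn}
  A \emph{site} is a word $w=0^{j_0}x$ with $x\in X^k$; its
  \emph{level} is $j_0+2sk$.
\end{defn}

The map $g\mapsto w*g$ is an isomorphism from $\aut(T)$ onto the group
of automorphisms supported in a subtree $T_w$, whose root has the level
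of $w$. For a fixed $k$, the subtrees $T_{wx}$ with $x\in X^k$ are
disjoint and contained in $T_w$.

For $\eta\in\{0,1\}^k$, let $X_\eta$ be the set of the $4^k$ words
$(v_1,\eta_1)\cdots(v_k,\eta_k)$, and put
\[y_\eta=\prod_{x\in X_\eta}x*a.\]
For a fixed $k$ these elements have disjoint supports. If $\zero$
denotes the word $0^k$, then $y_\zero=a^{4^k}$.

\begin{lem}\label{lem:lines}
  Let $\eta\in\{0,1\}^k$ and $\ell=4^k$. Then
  $y_\eta=(a^\ell)^{h_\eta}$, where $h_\eta$ is a product of at most
  $\ell$ elements $x*\varphi$. Moreover $y_\eta a^{-\ell}$ is a product
  of at most $\ell^2$ elements $x*\tau$. In both cases $x$ ranges over
  words in $X$ of length less than $k$.
\end{lem}
\begin{proof}
  For $k=0$ both products are empty. For $e\in\{0,1\}$ we have
  $y_{e\eta}=(\prod_{v\in V}v*y_\eta)^{\varphi^e}$, and
  $\prod_{v\in V}v*a^\ell=a^{4\ell}$. We may therefore take
  $h_{e\eta}=(\prod_v(v,0)*h_\eta)\varphi^e$, so that by induction
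  $h_\eta$ has at most $(\ell-1)/3$ factors. Similarly
  \[y_{e\eta}a^{-4\ell}
    =\Big(\prod_{v\in V}(v,e)*(y_\eta a^{-\ell})\Big)\tau^{e\ell},\]
  and $4\ell^2+\ell\le(4\ell)^2$.
\end{proof}

Our goal is to bound the following numbers by a multiple of $\eps$:
\[B_j=\max\{\eps,\ \delta(0^i*\varphi)/\rho_i,\
  \delta(0^i*\tau)/\rho_i:\ 0\le i\le j\}.\]

\begin{lem}\label{lem:move}
  Let $w$ be a site or a vertex, of level $j$. There is $u\in G$ such
  that $w*g=(0^j*g)^u$ for all $g\in\aut(T)$, and
  $\delta(u)\le CB_j\rho_j$. In particular $w*K\le K$. For a site we
  may take $C=7$, and then $\delta(w*\varphi)$ and $\delta(w*\tau)$ are
  at most $15B_j\rho_j$.
\end{lem}
\begin{proof}
  Put $\lambda_j=\sigma^j(a)$ for $j<2s$, and
  $\lambda_j=0^{j-2s}*\tau^{-1}$ for $j\ge2s$. Then $\lambda_j$ fixes
  $0^j$ with section $a$, and $\delta(\lambda_j)\le2B_j\rho_j$.

  We argue by induction on $w$, starting with $u=1$ for $w=0^{j_0}$.
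  Assume that $u$ has been found for a site $w$ of level $j$, and let
  $(v,e)\in X$. By~\eqref{eq:square} there is $i\in\{0,1,2,3\}$ with
  $v*g=(0^{2s}*g)^{a^{-i}}$ for all $g$. By~\eqref{eq:conj}, the
  element $\lambda_j^{-i}(0^j*\varphi)^eu$ works for $w(v,e)$. Its
  displacement is at most $\delta(u)+7B_j\rho_j$, while
  $\rho_{j+2s}=2\rho_j$.

  If $w$ is a vertex, then $u$ works for $w0$ and $\lambda_j^{-1}u$
  works for $w1$. The bound follows by summing a geometric series.
\end{proof}

\begin{lem}\label{lem:comm}
  For every $g\in K$ there is $C_g$ such that, for all $J\ge3s$ and all
  $p=2^\nu\ge8$,
  \[\delta(0^{J+s\nu}*g)\le
    C_g\max\{\delta(0^j*\tau^i):\ j<J+s,\ |i|\le2p\}.\]
\end{lem}
\begin{proof}
  Put $n=J+s\nu$, and for $0\le i<s$ put
  \[A_i=0^{J-3s+i}*\tau^{-2p},\qquad A'_i=0^{J+i}*\tau^{-p/4}.\]
  By~\eqref{eq:square}, $a^{2p}$ fixes $0^{s-i}$ with section $a_i^p$.
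  So $A_i$ fixes $0^J$ with section $a_i^p$, and by~\eqref{eq:powers}
  it fixes $0^n$ with section $a_i$. The element $A'_i$ is defined like
  $A_i$, with $J+3s$ and $p/8$ in place of $J$ and $p$. It therefore
  also fixes $0^n$ with section $a_i$, and it is supported below $0^J$.

  By~\eqref{eq:powers}, the section of $[A_i,A_j]$ at $0^J$ is
  $0^{s\nu}*[a_i,a_j]$. Consequently
  \[[[A_i,A_j],A'_l]=0^n*[[a_i,a_j],a_l].\]
  Now $K$ is the normal closure of the elements $[[a_i,a_j],a_l]$, and
  conjugation by $A_i$ sends $0^n*h$ to $0^n*h^{a_i}$. Hence $0^n*g$ is
  a word in the $A_i$ and $A'_i$ whose length depends only on $g$.
\end{proof}

\section{Displacement in $L^1$}\label{sec:disp}
We outline the argument first. The element $a^{4^k}$ is a product of
$4^k$ commuting copies of $a$. If the elements $w*\varphi$ move $f$
little, these copies can be varied independently, and by
Lemma~\ref{lem:thin} each of them costs about $2^k\eps$ instead of
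$4^k\eps$. We descend the tree in steps of decreasing length, keeping
few copies at each step, so that the errors are summable. This bounds
the displacement of powers of $\tau$. Lemma~\ref{lem:comm} then returns
a better bound on $B_j$ than the one we started from.

\subsection{Configurations}
\begin{defn}
  A \emph{configuration} of level $j$ consists of
  \begin{itemize}
  \item a non-empty set $W$ of sites $0^{j_0}x$ of level $j$, with a
    common $j_0$, and signs $e_w=\pm1$, such that
    $z=\prod_{w\in W}(w*a)^{e_w}$ belongs to $G$;
  \item a probability measure $P$ on $G$, carried by elements that act
    trivially on $T_w$ for all $w\in W$;
  \item a vector $H\in L^1(\Omega)$.
  \end{itemize}
  We write $n=|W|$, $F=Pf$, $\Gamma=\|zH-H\|$ and $D=\|H-F\|$.
\end{defn}

An element $g\in G$ supported in $\bigcup_{w\in W}T_w$ commutes with
$P$, and so satisfies $\|gF-F\|\le\delta(g)$.

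Consider a configuration of level $j$ and an integer $k\ge1$. Put
$\ell=4^k$, and let $\beta\ge15B_{j+2sk}\rho_{j+2sk}$. Define
\[y=z^\ell,\qquad\theta_{w,\eta}=(w*(y_\eta a^{-\ell}))^{e_w}\quad
  (w\in W,\ \eta\in\{0,1\}^k).\]
These elements of $G$ commute, and $\theta_{w,\zero}=1$. By
Lemmas~\ref{lem:lines} and~\ref{lem:move} we have
$\delta(\theta_{w,\eta})\le\ell^2\beta$. Let $\Theta$ be the family
consisting of $y$ and the $\theta_{w,\eta}$ with $\eta\ne\zero$, and put
\[S^t=\prod_{\theta\in\Theta}S^t_\theta,\qquad
  x_{w,\eta}^t=(\theta_{w,\eta}-1)S^tF,\qquad x^t=(1-y^{-1})S^tF.\]

\begin{lem}\label{lem:linear}
  For all $\theta\in\Theta$ and $i\in\Z$ we have
  \begin{equation}\label{eq:crude}
    \|\theta^iF-F\|\le2|i|\ell\Gamma+4(D+n\ell\beta).
  \end{equation}
  For all $t>0$ and all families $(\eta_w)_{w\in W}$ in $\{0,1\}^k$ we
  have
  \begin{equation}\label{eq:Y}
    \Big\|x^t+\sum_wx^t_{w,\eta_w}\Big\|\le Y(t):=
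    \ell\Gamma+3\sqrt{n/t}\,D+4n^2\ell^2\beta/\sqrt t.
  \end{equation}
\end{lem}
\begin{proof}
  Put $\tilde y=y\prod_w\theta_{w,\eta_w}=\prod_w(w*y_{\eta_w})^{e_w}$.
  Then $\tilde y=y^g$ for $g=\prod_ww*h_{\eta_w}$, and
  $\delta(g)\le n\ell\beta$. The vector $\tilde H=g^{-1}H$ therefore
  satisfies
  \[\|\tilde y\tilde H-\tilde H\|\le\ell\Gamma,\qquad
    \|\tilde H-F\|\le D+n\ell\beta.\]
  Hence $\|\tilde y^iF-F\|\le|i|\ell\Gamma+2(D+n\ell\beta)$. Each
  $\theta\in\Theta$ is such an element $\tilde y$ or a quotient of two
  of them, and~\eqref{eq:crude} follows.

  Next, $\tilde y$ is a product of at most $n+1$ distinct members of
  $\Theta$. Write $F=\tilde H+(F-\tilde H)$, and apply
  Lemma~\ref{lem:smooth}(2) to the second term:
  \[\|(\tilde y-1)S^tF\|\le\ell\Gamma+3\sqrt{n/t}\,(D+n\ell\beta).\]
  Finally $y^{-1}(\tilde y-1)=(1-y^{-1})+(\prod_w\theta_{w,\eta_w}-1)$.
  By Lemma~\ref{lem:smooth}(3), the vector
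  $(\prod_w\theta_{w,\eta_w}-1)S^tF$ is within $n^2\ell^2\beta/\sqrt t$
  of $\sum_wx^t_{w,\eta_w}$.
\end{proof}

\subsection{One step}
A configuration is \emph{of type $k$} if $4^k\le n\le k^74^k$. We then
put
\[Q=2^k,\qquad R=Q^{100},\qquad m_k=RQ^{3/4},\qquad
  \Psi=\frac{\Gamma+D/m_k}{\sqrt n}.\]

\begin{lem}\label{lem:step}
  Let $k$ be larger than some absolute constant, and let
  $k'\in\{k-1,k\}$. Consider a configuration of level $j$ and type $k$,
  and $\beta$ as above. Then there is a configuration of level $j+2sk$
  and type $k'$ whose data, marked with primes, satisfy
  \[\Psi'\le(1+C/k^2)\,Q\Psi+Q^{-91}\beta,\qquad
    \|F'-F\|\le Q^9(R\Psi+\beta).\]
\end{lem}
\begin{proof}
  We choose the new configuration at random. Put
  $q=\lfloor\sqrt n/k^3\rfloor$. Let $\eta_w,\eta'_w$ be uniform in
  $\{0,1\}^k\setminus\{\zero\}$, let $b_w$ be as in
  Lemma~\ref{lem:thin}, and put
  \[U=\{w\in W:\ b_w=1,\ \eta_w\ne\eta'_w\}.\]
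  Then $|U|$ is binomial, with mean
  \[M=\Big(1-\frac1{Q-1}\Big)\frac n{2q^2}\in[k^6/4,\,2k^6].\]
  Let $W'$ be the union, over $w\in U$, of $wX_{\eta_w}$ with sign
  $e_w$ and of $wX_{\eta'_w}$ with sign $-e_w$. Thus $n'=2\ell|U|$, and
  \[z'=\xi\xi'^{-1},\quad\text{where}\quad
    \xi=\prod_{w\in U}\theta_{w,\eta_w},\quad
    \xi'=\prod_{w\in U}\theta_{w,\eta'_w}.\]
  Call \emph{inner} the $2|U|$ members of $\Theta$ that occur in $\xi$
  and $\xi'$, and \emph{outer} the others. Write accordingly
  $S^t=S^t_\own S^t_\oth$. The outer elements act trivially on the
  subtrees $T_{w'}$ with $w'\in W'$. So, with $t=R^2$, we may put
  \[P'=S^t_\oth P,\qquad F'=S^t_\oth F,\qquad H'=S^tF.\]

  We first estimate $\Gamma'=\|(\xi-\xi')S^tF\|$. Apply
  Lemma~\ref{lem:smooth}(3) to $\xi$ and to $\xi'$, and then
  Lemma~\ref{lem:thin}(1) to~\eqref{eq:Y}. We get
  $\E\Gamma'\le Y(t)/q+2n^2\ell^2\beta/R$. Since
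  $\sqrt n\le k^{7/2}Q$ and $\ell=Q^2$, we have $3\sqrt n/R\le\ell/m_k$
  for large $k$. Hence
  \begin{equation}\label{eq:gamma}
    \E\Gamma'\le\frac\ell q\sqrt n\,\Psi+6n^2\ell^2\beta/R.
  \end{equation}

  Next we estimate $D'=\|(1-S^t_\own)S^t_\oth F\|$, using the
  intermediate time $t_0=t/Q$. From
  $1-S^t_\own=(1-S^{t_0}_\own)+(1-S^{t-t_0}_\own)S^{t_0}_\own$ we get
  \[D'\le\|(1-S^{t_0}_\own)F\|+\|(1-S^{t-t_0}_\own)S^{t_0}F\|.\]
  By Lemma~\ref{lem:smooth}(1) and~\eqref{eq:crude}, the first term has
  expectation at most
  \[2M\big(2\sqrt{2t_0}\,\ell\Gamma+4(D+n\ell\beta)\big).\]
  The second term is at most
  $\sqrt{2t}\sum_{w\in U}(\|x^{t_0}_{w,\eta_w}\|+\|x^{t_0}_{w,\eta'_w}\|)$.
  Each $w$ lies in $U$ with probability $M/n$, and given this event
  each of $\eta_w,\eta'_w$ is still uniform. By
  Lemma~\ref{lem:thin}(2) with $\eta'=\zero$, the second term therefore
  has expectation at most $8\sqrt2\,RM\,Y(t_0)/\sqrt n$. Since
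  $\sqrt n\ge Q$, these bounds add up to
  \[\E D'\le Ck^6\big(RQ^{-1/2}\ell\Gamma+Q^{1/2}D
    +Q^{1/2}n^2\ell^2\beta\big).\]
  Now $m_{k'}\ge2^{-101}m_k$ and $q\le k^{1/2}Q$, so for large $k$
  \begin{equation}\label{eq:D}
    \begin{split}
      \E D'/m_{k'}&\le Ck^6\big(Q^{-5/4}\ell\Gamma+Q^{1/2}D/m_k
      +Q^{-1/4}n^2\ell^2\beta/R\big)\\
      &\le k^{-2}\,\frac\ell q\sqrt n\,\Psi+n^2\ell^2\beta/R.
    \end{split}
  \end{equation}

  We now fix an outcome. By Chebyshev's inequality, the event
  $\big||U|-M\big|\le M/k^2$ has probability at least $1-4/k^2$. We
  have $7n^2\ell^2\le7k^{14}Q^8\le Q^9$. So, by~\eqref{eq:gamma}
  and~\eqref{eq:D}, some outcome in that event satisfies
  \[\Gamma'+D'/m_{k'}\le(1-4/k^2)^{-1}
    \Big((1+k^{-2})\frac\ell q\sqrt n\,\Psi+Q^{-91}\beta\Big).\]
  For this outcome $k^64^k/4\le n'\le6k^64^k$, so the new configuration
  is of type $k'$. Moreover $\sqrt{n'}\ge(1-C/k^2)Q\sqrt n/q$ and
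  $\sqrt{n'}\ge2$. Dividing by $\sqrt{n'}$ gives the first inequality
  of the lemma.

  Finally $\Theta$ has at most $nQ$ members, and $m_k\le R\ell$. By
  Lemma~\ref{lem:smooth}(1) and~\eqref{eq:crude},
  \[\|F'-F\|\le4nQ\,(R\ell\sqrt n\,\Psi+n\ell\beta)
    \le Q^9(R\Psi+\beta).\qedhere\]
\end{proof}

\subsection{Iteration}
\begin{prop}\label{prop:powers}
  For every large enough integer $\kappa$ there is $C_\kappa$ such
  that, for all $j\ge0$ and $|i|\le2^{100\kappa}$,
  \[\delta(0^j*\tau^i)\le\rho_j\,(C_\kappa\eps+2^{25\kappa}B_{j+2s}).\]
\end{prop}
\begin{proof}
  Write $B=B_{j+2s}$; constants without subscript do not depend on
  $\kappa$. If $j<4s\kappa$ only finitely many elements are involved,
  and the claim is clear. Otherwise we can write
  \[j=j_0+2sk_1+2s(k_1+k_2+\dots+k_N),\qquad0\le j_0<2s(\kappa+1),\]
  where $k_1\ge\dots\ge k_N=\kappa$, and each integer between $\kappa$
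  and $k_1$ occurs once or twice. Indeed, take $k_1$ maximal with
  $k_1+\sum_{k=\kappa}^{k_1}k\le\lfloor j/2s\rfloor$. The remainder $r$
  is at most $k_1+1$, and if $r\ge\kappa$ we repeat the value
  $\min(r,k_1)$.

  Start with the configuration of level $j_0+2sk_1$ given by
  \[z=0^{j_0}*\tau^{4^{k_1-1}}=0^{j_0}*(y_{10\cdots0}\,y_\zero^{-1}),
    \qquad P=1,\qquad H=f.\]
  It has $n=2\cdot4^{k_1}$, $D=0$ and $\Gamma\le C_\kappa4^{k_1}\eps$.
  So it is of type $k_1$, and $\Psi\le C_\kappa2^{k_1}\eps$.

  Apply Lemma~\ref{lem:step} with $k=k_1,\dots,k_N$ in turn, ending at
  a configuration of level $j$ and type $\kappa$. In a step starting at
  level $h$ we have $\rho_{h+2sk}=Q\rho_h$, and we take
  $\beta=15BQ\rho_h$. The ratio $\Psi/\rho_h$ is then multiplied by at
  most $1+C/k^2$, and increased by at most $15Q^{-91}B$. Since
  $\prod(1+C/k^2)$ converges, each configuration of the sequence, of
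  level $h$ and type $k$, satisfies
  \begin{equation}\label{eq:psi}
    \Psi\le\rho_h\,(C_\kappa\eps+C2^{-91k}B).
  \end{equation}
  The step that starts there therefore moves $F$ by at most
  $\rho_h(C_\kappa2^{109k}\eps+C2^{18k}B)$. At least $k-\kappa$ steps
  remain, so $\rho_h\le2^{-\kappa(k-\kappa)}\rho_j$. For
  $\kappa\ge110$ we sum geometric series, and find for the last
  configuration
  \begin{equation}\label{eq:back}
    \|F-f\|\le\rho_j\,(C_\kappa\eps+C2^{18\kappa}B).
  \end{equation}

  Choose a site $w$ of the last configuration, and
  apply~\eqref{eq:crude} with $k=1$ and $\beta=30B\rho_j$. In that case
  $\theta_{w,1}=(w*\tau)^{\pm1}$. Since $|i|\le m_\kappa$, and
  $8m_\kappa\sqrt n\le2^{102\kappa}$ for large $\kappa$, we get
  from~\eqref{eq:psi}
  \[\|(w*\tau^i)F-F\|\le8m_\kappa\sqrt n\,\Psi+16n\beta
    \le\rho_j\,(C_\kappa\eps+C2^{11\kappa}B).\]
  Replacing $F$ by $f$ costs twice~\eqref{eq:back}. Replacing $w$ by
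  $0^j$ costs $14B\rho_j$, by Lemma~\ref{lem:move}. The total is at
  most $\rho_j(C_\kappa\eps+C2^{18\kappa}B)$, and
  $C2^{18\kappa}\le2^{25\kappa}$ for large $\kappa$.
\end{proof}

\begin{prop}\label{prop:disp}
  For every $g\in K$ and every vertex $v$ of level $n$, we have
  $\delta(v*g)\le C_g\rho_n\eps$.
\end{prop}
\begin{proof}
  Apply Lemma~\ref{lem:comm} with $\nu=100\kappa-1$ and $n=J+s\nu$, and
  then Proposition~\ref{prop:powers}. We have
  $\rho_{J+s}=2^{1-50\kappa}\rho_n$ and $J+3s<n$. So, for all
  $n\ge n_0=s(\nu+3)$,
  \begin{equation}\label{eq:boot}
    \delta(0^n*g)/\rho_n\le C_g\,(C_\kappa\eps+2^{1-25\kappa}B_{n-1}),
  \end{equation}
  where $C_g$ does not depend on $\kappa$. Fix $\kappa$ so large that
  $2^{1-25\kappa}C_g\le\frac12$ for $g=\varphi$ and $g=\tau$. Then
  \[B_n\le\max\{B_{n-1},\ C\eps+\tfrac12B_{n-1}\}\qquad(n\ge n_0).\]
  Since $B_{n_0}\le C\eps$, the whole sequence $B_n$ is bounded by a
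  constant times $\eps$.

  Now~\eqref{eq:boot} proves the claim for $v=0^n$, the levels $n<n_0$
  being trivial. Lemma~\ref{lem:move} extends it to all vertices.
\end{proof}

\section{Geometric and Analytic Properties}
From now on $G$ acts on functions by $(gf)(x)=f(xg)$, and constants may
also depend on $p$ and $\mu$.

The lower bound on F\o lner sets is a direct-sum argument, as
in~\cite{EZ}, with Proposition~\ref{prop:disp} in place of a bound on
word length.

\begin{prop}\label{prop:lower}
  We have $\Fol(r)\ge\exp(cr^{2s})$ for $r\ge1$, and
  $\Lambda_p(v)\ge c(\log v)^{-1/2s}$ for $v\ge2$ and $1\le p<\infty$.
\end{prop}
\begin{proof}
  Let $A\subset G$ be finite and non-empty, and take $f=1_A/|A|$ in
  $\ell^1(G)$, so that $\eps=\max_i|Aa_i\triangle A|/|A|$. Suppose that
  $\delta(v*\tau)\le1$ for all vertices $v$ of level $n$. Let $Z$ be
  uniform in $A$. For each such $v$, the element $Z(v*\tau)$ lies in
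  $A$ with probability at least $\frac12$.

  The non-trivial cyclic groups $\langle v*\tau\rangle$ generate their
  direct product. Describe $Z$ by its left coset modulo this product
  and by its $2^n$ coordinates $Z_v$ in that coset. By the chain rule,
  the entropy of $Z$ is at least the sum over $v$ of the entropy of
  $Z_v$ conditioned on all the other data. That is,
  \[\log|A|\ge\sum_v\E\log|A\cap Z\langle v*\tau\rangle|
    \ge2^{n-1}\log2.\]
  Choose the least $n\ge0$ for which the inequality
  $\log|A|\ge2^{n-1}\log2$ fails. Then $\delta(v*\tau)>1$ for some $v$
  of level $n$, and Proposition~\ref{prop:disp} gives
  \begin{equation}\label{eq:iso}
    \max_i|Aa_i\triangle A|\ge c\,|A|\,(\log(2|A|))^{-1/2s}.
  \end{equation}
  Since $\Fol(r)\ge2$, this proves the first claim.

  Let now $f$ be supported on at most $v$ points, and put $g=|f|^p$.
  Integrating~\eqref{eq:iso} over the level sets of $g$ gives
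  $\sum_i\|a_ig-g\|_1\ge c(\log v)^{-1/2s}\|f\|_p^p$. By H\"older's
  inequality, $\|a_ig-g\|_1\le2p\|f\|_p^{p-1}\|a_if-f\|_p$.
\end{proof}

For $p\le2$ the matching upper bound can be deduced from~\cite{BV}. We
give a direct construction that works for all $p$. It combines the
halving of conductances in~\cite{BV} with product measures, in the
spirit of~\cite{JNS}.

\begin{prop}\label{prop:upper}
  We have $\Fol(r)\le\exp(Cr^{2s})$ for $r\ge1$, and
  $\Lambda_p(v)\le C(\log v)^{-1/2s}$ for $v\ge2$ and $1\le p<\infty$.
\end{prop}
\begin{proof}
  Put $G^0=G$ and $G^{n+1}=G^n\wr\langle\pi\rangle\le\aut(T)$; all
  these groups contain $G$. We construct positive probability measures
  $\mu_n$ on $G^n$, and write
  \[Y_{n,i}(x)=\log\frac{\mu_n(xa_i)}{\mu_n(x)},\quad
    \chi_{n,i}(t)=\log\sum_x\mu_n(x)e^{tY_{n,i}(x)},\quad
    N_n=\sum_x\mu_n(x)^{1/2}.\]
  Let $\mu_0(x)$ be proportional to $e^{-c_0|x|}$, where $|x|$ is the
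  word length and $c_0=2\log(4s)$. Then $N_0<\infty$,
  $|Y_{0,i}|\le c_0$ and $0\le\chi_{0,i}''\le c_0^2$.

  Given $\mu_n$, write $b,Y,\chi$ for
  $a_{s-1},Y_{n,s-1},\chi_{n,s-1}$, and put
  \[\mu_{n+1}(\pi^e\pair|x,x'|)=\tfrac12e^{-\chi(1/2)}\,
    \mu_n(x)\sqrt{\mu_n(x')\mu_n(x'b^{-1})}.\]
  Right multiplication by $a_i$ with $i>0$ replaces $x$ by $xa_{i-1}$,
  so $Y_{n+1,i}=Y_{n,i-1}(x)$ and $\chi_{n+1,i}=\chi_{n,i-1}$. Right
  multiplication by $a_0$ gives $\pi^{e+1}\pair|x',xb|$, so
  $Y_{n+1,0}=\frac12(Y(x)+Y(x'b^{-1}))$ and
  \[\chi_{n+1,0}(t)=\chi(\tfrac t2)+\chi(\tfrac{1+t}2)-\chi(\tfrac12).\]
  Thus $|Y_{n,i}|\le c_0$ always, and
  $\sup\chi_{n+1,0}''\le\frac12\sup\chi''$. For $n=s\nu$ we obtain
  \[0\le\chi_{n,i}''\le\varsigma^2\quad\text{for all }i,
    \qquad\text{where }\varsigma=c_02^{-\nu/2}.\]
  Also $\chi(\frac12)\ge-c_0/2$, so the Cauchy--Schwarz inequality
  gives $N_{n+1}\le CN_n^2$. Hence $\log N_n\le C2^n$.

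  Let $n=s\nu$. Since $\chi_{n,i}$ vanishes at $0$ and $1$, we have
  $|\chi_{n,i}'(0)|\le\varsigma^2$, and therefore
  $\chi_{n,i}(\pm1/\varsigma)\le c_0+\frac12$. So the $p$th moment of
  $|Y_{n,i}|$ under $\mu_n$ is at most $C\varsigma^p$. As $Y_{n,i}$ is
  bounded, the unit vector $f_0=\mu_n^{1/p}$ of $\ell^p(G^n)$ satisfies
  $\|a_if_0-f_0\|_p\le C\varsigma$.

  Put $u=4^{-p}N_n^{-2}$ and $f=\max(f_0-u^{1/p},0)$. Then
  $\|a_if-f\|_p\le C\varsigma$, and $f$ is supported on at most
  $1/u\le\exp(C2^{s\nu})$ points. Moreover
  \[\|f_0-f\|_p^p=\sum_x\min(\mu_n(x),u)\le u^{1/2}N_n=2^{-p},\]
  so $\|f\|_p\ge\frac12$. Both $\|f\|_p^p$ and $\sum_i\|a_if-f\|_p^p$
  are sums over the cosets $xG$. Restricting $f$ to the best coset and
  translating it to $G$, we get
  $\Lambda_p(\exp(C2^{s\nu}))\le C2^{-\nu/2}$ for all $\nu$. This is
  the second claim. The first follows by taking $p=1$ and passing to a
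  level set.
\end{proof}

The remaining statements follow by standard arguments
(see~\cite{Coulhon,BPS}), which we include. Let $\mathsf M$ be the
operator $\sum_g\mu(g)g$ on $\ell^2(G)$, and let $\mathbf e$ be the
indicator function of the identity. We have
$\langle(1-\mathsf M)f,f\rangle\asymp\sum_i\|a_if-f\|_2^2$. By the last
two propositions,
\begin{equation}\label{eq:profile}
  \inf\big\{\langle(1-\mathsf M)f,f\rangle:\ \|f\|_2=1,\
  |\operatorname{supp}f|\le v\big\}\asymp(\log v)^{-1/s}.
\end{equation}

\begin{prop}\label{prop:return}
  We have $-\log\mu^{2n}(1)\asymp n^{s/(s+1)}$.
\end{prop}
\begin{proof}
  It suffices to consider large $n$. Let $f$ be a nearly optimal unit
  vector in~\eqref{eq:profile}, for $\log v=n^{s/(s+1)}$. By Jensen's
  inequality, and since $\mu^{2n}$ is largest at the identity,
  \[(1-Cn^{-1/(s+1)})^{2n}\le\langle\mathsf M^{2n}f,f\rangle
    \le\mu^{2n}(1)\|f\|_1^2\le v\,\mu^{2n}(1).\]
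  This gives $-\log\mu^{2n}(1)\le Cn^{s/(s+1)}$.

  For the converse put $\mathsf L=(1+\mathsf M)/2$,
  $g=\mathsf L^n\mathbf e$ and $u_n=\|g\|_2^2$. The function
  $h=\max(g-u_n/4,0)$ is supported on at most $4/u_n$ points, and
  $\|h\|_2^2\ge u_n/2$. With $L_n=\log(4/u_n)$, we get
  from~\eqref{eq:profile}
  \[u_n-u_{n+1}\ge\langle(1-\mathsf L)g,g\rangle
    \ge\langle(1-\mathsf L)h,h\rangle\ge c\,u_nL_n^{-1/s}.\]
  Hence $L_{n+1}\ge L_n+cL_n^{-1/s}$, so that
  $L_{n+1}^{1+1/s}\ge L_n^{1+1/s}+c$ and $L_n\ge(cn)^{s/(s+1)}$.
  Finally $\mu^{2k}(1)$ is non-increasing in $k$, so
  $u_n\ge4^{-n}\sum_k\binom{2n}{2k}\mu^{2k}(1)\ge\frac12\mu^{2n}(1)$.
\end{proof}

\begin{prop}\label{prop:spectrum}
  Let $\Pi$ be the spectral projection of $\mathsf M$ for
  $[1-\lambda,1]$, and let $N(\lambda)=\|\Pi\mathbf e\|_2^2$. Then
  $-\log N(\lambda)\asymp\lambda^{-s}$ as $\lambda\to0$.
\end{prop}
\begin{proof}
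  For $\lambda\le\frac12$ we have
  $N(\lambda)\le(1-\lambda)^{-2n}\mu^{2n}(1)
  \le\exp(4\lambda n-cn^{s/(s+1)})$. Taking for $n$ a small multiple of
  $\lambda^{-s-1}$ gives $N(\lambda)\le\exp(-c\lambda^{-s})$.

  By~\eqref{eq:profile} there is a unit vector $f$, supported on
  $v\le\exp(C\lambda^{-s})$ points, with
  $\langle(1-\mathsf M)f,f\rangle\le\lambda/2$. Since $\Pi$ commutes
  with left translations,
  $\frac12\le\|\Pi f\|_2^2\le\|f\|_1^2N(\lambda)\le vN(\lambda)$.
\end{proof}

\begin{prop}\label{prop:entropy}
  The entropy of $\mu^n$ is at least $cn^{s/(s+1)}$. If $s=2$ and $\mu$
  is uniform on $\{a_0^{\pm1},a_1^{\pm1}\}$, it is $\asymp n^{2/3}$.
\end{prop}
\begin{proof}
  By Jensen's inequality the entropy is at least
  $-\log\sum_x\mu^n(x)^2=-\log\mu^{2n}(1)$, and we apply
  Proposition~\ref{prop:return}.

  The upper bound comes from~\cite{BV}. There a function
  $\nu\colon G_2\to\{0,1,2,\dots\}$ is constructed such that
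  $|\{\nu\le k\}|\le C_0^k$ for some constant $C_0$, and
  $\sum_x\mu^n(x)\nu(x)\le Cn^{2/3}$ for the simple random walk. We
  have $\sum_x(2C_0)^{-\nu(x)}\le2$. By Gibbs' inequality, the entropy
  of $\mu^n$ is at most $\log2+Cn^{2/3}\log(2C_0)$.
\end{proof}

\end{document}
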